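\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\fg{{\mathfrak g}}
\def\ffi{{\mathfrak i}}
\def\fj{{\mathfrak j}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fw{{\mathfrak w}}
\def\fL{{\mathfrak L}}
\def\slt{{\mathfrak{sl}_2}}
\def\ep{\varepsilon}
\def\Sym{\operatorname{Sym}}
\def\Def{\operatorname{Def}}
\def\wt{\operatorname{wt}}
\def\ad{\operatorname{ad}}

\begin{document}
\pagestyle{plain}

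\title{Deformations of free field algebras are $\cW$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO$ be a free field algebra with finitely many bosonic and fermionic generators of arbitrary positive weights in $\frac12\ZZ$. Heisenberg and symplectic fermion algebras are examples. We classify the deformations of $\cO$. Each one is the quantum Drinfeld--Sokolov reduction of a Lie superalgebra with an invariant form and an action of $\slt$, and these data are unique. The same description holds on a Zariski neighborhood of $\cO$ in the variety of all freely generated vertex algebras of its type. It follows that every freely generated $\cW$-algebra with a nondegenerate limit at infinite central charge is a Drinfeld--Sokolov reduction, which answers a question going back to Bowcock and Watts. Finally, we classify the positively graded, freely generated Poisson vertex algebras with nondegenerate central term.
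\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras often come in families, and a family is frequently best understood through its most degenerate member. Creutzig and Linshaw \cite{CLI} solved the Hilbert problem for the symplectic fermion algebra $\cA(n)$. One motivation was that an affine vertex superalgebra degenerates at large level to a free field algebra $\cH(n)\otimes\cA(r)$, so finiteness theorems for orbifolds of free fields carry over to generic level. They later showed that the $\cW$-algebras $\cW^k(\fg,f)$ degenerate in the same way, once free fields of higher weight are allowed \cite{CLII}. For finite groups, the Hilbert problem has since been solved without reference to free fields \cite{R}. Our subject is the converse question: {\it which vertex algebras are deformations of free field algebras?}

This is a precise form of the classification problem for $\cW$-algebras. In 1992, Bowcock and Watts \cite{BW} considered $\cW$-algebras that exist for generic central charge and have a good limit as $c\to\infty$. To each one they attached a finite-dimensional Lie superalgebra with an $\slt$-subalgebra, and they showed that Drinfeld--Sokolov reduction realizes such pairs. Whether the pair determines the $\cW$-algebra, so that the Drinfeld--Sokolov list is complete, was left open. Completeness within a class of Hamiltonian reductions was studied in \cite{FORT}. Uniqueness theorems are known for particular generating types, by direct analysis of the Jacobi identities; see for example \cite{L,KL}. To our knowledge there has been no general result.

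We answer the question for all finite generating types at once. Let $\cO$ be generated by a finite-dimensional superspace $Q=\bigoplus_h Q_h$ of fields of positive weights $h\in\frac12\ZZ$, whose operator products are nondegenerate multiples of $(z-w)^{-2h}$. Let $V_j$ be the irreducible $\slt$-module of dimension $2j+1$. The space
$$\fw=\bigoplus_{h\geq 1}Q_h\otimes V_{h-1}$$
carries a natural nondegenerate supersymmetric form $\kappa$. Let $X$ be the scheme of Lie superalgebra structures on $\fw$ for which $\kappa$ is invariant and $\slt$ acts by derivations. Quantum Drinfeld--Sokolov reduction attaches a vertex algebra $\cW(m)$ to each $m\in X$, and $\cW(0)=\cO$. Our main result, Theorem \ref{main}, is the following.
\begin{quote}
{\it Every deformation of $\cO$, over any complete Noetherian local base, is isomorphic to some $\cW(m)$. Every isomorphism $\cW(m)\to\cW(m')$ comes from an isomorphism of the Lie-theoretic data.}
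\end{quote}
The conclusion is not only formal. The vertex algebras freely generated by $Q$ form an affine variety, and Theorem \ref{open} says that a Zariski neighborhood of $\cO$ in this variety consists of algebras $\cW(m)$. In particular, a freely generated vertex algebra whose structure constants are close enough to those of $\cO$ is a $\cW$-algebra.

\subsection{Deformable $\cW$-algebras and Poisson vertex algebras}
In general the action of $\slt$ on $\fw$ need not be inner. In the setting of Bowcock and Watts it is, and we obtain exactly the algebras of Kac, Roan and Wakimoto \cite{KRW}; see Theorem \ref{bw}. When the Bowcock--Watts Lie algebra is semisimple, the pair determines the family up to reparametrization of the levels. For instance, a deformable algebra of type $\cW(2,3,\dots,N)$ is $\cW^k(\mathfrak{sl}_N)$. One of type $\cW(2,4,\dots,2n)$, the type of the orbifold $\cA(n)^{Sp(2n)}$ in \cite{CLI}, is a principal $\cW$-algebra of type $B_n$ or $C_n$.

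For Poisson vertex algebras no closeness assumption is needed. Theorem \ref{poisson} says that every graded Poisson vertex algebra on $\Sym(\CC[T]\otimes Q)$ with the same central term as $\cO$ is a classical $\cW$-algebra.

\subsection{The method}
We never solve the nonlinear Jacobi identities. The proof rests on three observations.
\begin{enumerate}
\item First-order deformations of $\cO$ are given by $\slt$-invariant alternating trilinear forms on $\fw$.
\item A form that extends to second order satisfies the Jacobi identity.
\item Drinfeld--Sokolov reduction gives a flat family over the whole scheme $X$, including its nilpotents.
\end{enumerate}
Since $X$ is cut out by quadrics, Nakayama's lemma then leaves no room for other deformations.

Observation (1) is close to the computation of variational Poisson cohomology in \cite{DKII}. For free bosons and fermions it is contained in \cite{BDK}, and for Heisenberg algebras also in \cite{KQ}. Observation (2) is the idea of \cite{BW}, which we phrase using Hayashi's bracket on a center \cite{H}. Observation (3) is the construction of \cite{KRW,KW} over a general base. The decoupling of fields of weight $\frac12$ goes back to \cite{GS}. A parallel statement in physics is that matter-free higher spin theories in three dimensions are Chern--Simons theories \cite{GMS}.

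We do not classify components of the variety of freely generated vertex algebras that avoid the free field locus. Nor do we treat infinitely many generators, or deformations of the orbifolds $\cO^G$, which include the families of \cite{dBFH}.

\section{Vertex algebras}
We use the $\lambda$-bracket notation of \cite{K}, with translation operator $T$. All algebras are superalgebras, and signs follow the Koszul rule. Vertex algebras are graded by weight in $\frac12\ZZ$, with $\wt(a_{(k)}b)=\wt a+\wt b-k-1$. No relation between weight and parity is imposed. Morphisms and derivations are even and preserve weight.

\subsection{Free field algebras}
Fix a finite-dimensional superspace $Q=\bigoplus_{h\in\frac12\ZZ_{>0}}Q_h$ with a nondegenerate even bilinear form. We assume that the $Q_h$ are mutually orthogonal, and that $(b,a)=(-1)^{|a||b|+2h}(a,b)$ on $Q_h$. The {\it free field algebra} $\cO=\cO(Q)$ is freely generated by $Q$, with
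\begin{equation}\label{free}
[a_\lambda b]=(a,b)\lambda^{2h-1},\qquad a\in Q_h,\quad b\in Q.
\end{equation}
For $Q=Q_1$ this is $\cH(n)\otimes\cA(r)$. For $Q=Q_{1/2}$ it is a product of $\beta\gamma$-systems and free fermions.

The creation modes supercommute, so $\cO=\Sym(\CC[T]\otimes Q)$ as a $\CC[T]$-module. The number of factors in a monomial is its {\it degree}, and $\langle v\rangle$ denotes the component of $v$ of degree zero. For $a\in Q$, the operator $a_\lambda=[a_\lambda\,\cdot\,]$ is a derivation of the symmetric algebra, and $a_\lambda(T^kb)=\lambda^k[a_\lambda b]$ for $b\in Q$. Nondegeneracy of the form gives the following.

\begin{lemma}\label{contract}
Send $v\in\cO$ to the map $(a_1,\dots,a_r)\mapsto\langle (a_1)_{p_1}\cdots(a_r)_{p_r}v\rangle$. This identifies the degree $r$ part of $\cO$ with the supersymmetric multilinear maps $Q^r\to\CC[p_1,\dots,p_r]$ whose value on $a_i\in Q_{h_i}$ is divisible by $\prod_ip_i^{2h_i-1}$. Here permutations act on the $a_i$ and the $p_i$ together. The operator $T$ becomes multiplication by $p_1+\dots+p_r$.
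\end{lemma}

Let $G$ be the group of even, weight-preserving isometries of $Q$.

\begin{lemma}\label{aut}
The automorphism group of $\cO$ is $G$, and its derivation algebra is the Lie algebra of $G$.
\end{lemma}

\begin{proof}
By Lemma \ref{contract}, $Q_h$ is the space of elements of weight $h$ whose $\lambda$-bracket with every generator of lower weight vanishes. By induction on $h$, automorphisms and derivations preserve each $Q_h$.
\end{proof}

\subsection{Deformations}
By a {\it local base} we mean a complete Noetherian local $\CC$-algebra $(A,\fm)$ with residue field $\CC$. A {\it deformation} of $\cO$ over $A$ is a graded vertex algebra $\cV$ over $A$ whose weight spaces are finite free modules, together with an isomorphism $\cV/\fm\cV\cong\cO$. Let $\Def(A)$ be the set of isomorphism classes.

After choosing bases, a deformation is a solution of polynomial equations for the structure constants on $\cO\otimes A$. An isomorphism is a change of basis congruent to the identity. Hence $\Def$ satisfies Schlessinger's conditions (H1) and (H2), and $\Def(\CC[\ep])$ is a vector space, where $\ep^2=0$. If it has finite dimension $s$, there is a {\it hull} \cite[Theorem 2.11]{S}. This is a deformation over a ring $\CC[[t_1,\dots,t_s]]/\ffi$, with $\ffi\subset(t_1,\dots,t_s)^2$, that is universal to first order and induces every deformation by base change.

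We also use a standard fact. Suppose $A$ is Artinian and $C$ is a complex of free $A$-modules such that $C/\fm C$ has cohomology only in degree zero. Then the same is true of $C$, and $H^0(C)$ is free with reduction $H^0(C/\fm C)$.

\subsection{Quadratic Lie superalgebras}
Let $e,x,f$ be a basis of $\slt$ with $[x,e]=e$ and $[x,f]=-f$. Put $\fw=\bigoplus_{h\geq1}Q_h\otimes V_{h-1}$, with $V_{h-1}$ even, and let $\fw_j$ be the $j$-eigenspace of $x$. The invariant form on $V_{h-1}$ has symmetry $(-1)^{2h}$. Its product with the form on $Q_h$ therefore defines a nondegenerate, even, supersymmetric, $\slt$-invariant form $\kappa$ on $\fw$. The group $G$ acts on $\fw$.

Let $E$ be the space of even, super-alternating, $\slt$-invariant trilinear forms on $\fw$. For a commutative $\CC$-algebra $A$, an element $m\in E\otimes A$ defines a bracket on $\fw\otimes A$ by $\kappa([u,v]_m,w)=m(u,v,w)$. Let $X\subset E$ be the closed subscheme defined by the Jacobi identity for this bracket. Its ideal is generated by quadratic forms, and we do not pass to the radical.

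\section{First-order deformations}

Let $\cV$ be a deformation over $\CC[\ep]$, and choose an even, weight-preserving lift $a\mapsto\tilde a$ of $Q$. Then
$$[\tilde a_\lambda\tilde b]=[a_\lambda b]+\ep\,\gamma_\lambda(a,b),\qquad\gamma_\lambda(a,b)\in\cO[\lambda].$$
The map $\gamma$ is even, and $\gamma_\lambda(a,b)$ has weight $\wt a+\wt b-1$ if $\lambda$ is given weight one. Since $[a_\lambda b]$ is central, skew-symmetry and the Jacobi identity say that
\begin{gather}
\gamma_\lambda(a,b)=-(-1)^{|a||b|}\gamma_{-\lambda-T}(b,a),\label{skew}\\
[a_\lambda\gamma_\mu(b,c)]-(-1)^{|a||b|}[b_\mu\gamma_\lambda(a,c)]=[\gamma_\lambda(a,b)_{\lambda+\mu}c].\label{jac}
\end{gather}
We call any such $\gamma$ a {\it cocycle}. Changing the lift by $\ep\beta$, with $\beta:Q\to\cO$ even and weight-preserving, adds the {\it coboundary} $[\beta(a)_\lambda b]+[a_\lambda\beta(b)]$. These conditions respect degree, and a coboundary of degree $r$ comes from a map $\beta$ of degree $r+1$.

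\begin{prop}\label{first}
There is a linear map $\tau$ from cocycles to a space isomorphic to $E$, whose kernel is the space of coboundaries. It depends only on the degree one part of a cocycle.
\end{prop}

\begin{proof}
Fix $n\geq2$ and homogeneous $a_i\in Q_{h_i}$ for $i=1,\dots,n$. Set
$$P=\CC[p_1,\dots,p_n]/(p_1+\dots+p_n),\qquad K_i=p_i^{2h_i-1}.$$
For $i\neq j$, let $\Gamma_{ij}\in P$ be obtained by applying all the operators $(a_k)_{p_k}$ with $k\neq i,j$ to $\gamma_{p_i}(a_i,a_j)$, taking the degree zero component, and inserting the Koszul sign of the reordering. By Lemma \ref{contract}, these polynomials determine the degree $n-2$ part of $\gamma$. They are homogeneous of degree $\sum_ih_i-n+1$.

In \eqref{skew}, $T$ acts as $-p_i-p_j$. In \eqref{jac}, we first rewrite the right side by skew-symmetry. We obtain
\begin{equation}\label{gam}
\Gamma_{ij}=-\Gamma_{ji},\qquad\Gamma_{ij}+\Gamma_{jk}=\Gamma_{ik},\qquad\Gamma_{ij}\in P\prod_{k\neq i,j}K_k.
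\end{equation}
Similarly, contracting $\beta(a_j)$ with all the other $a_k$ gives a polynomial $B_j$, and the coboundary of $\beta$ has $\Gamma_{ij}=B_j-B_i$. So we must solve
\begin{equation}\label{solve}
\Gamma_{ij}=B_j-B_i,\qquad B_j\in P\prod_{k\neq j}K_k.
\end{equation}

It is enough to do this for each tuple of basis vectors. Indeed, we may then take homogeneous parts and average over the symmetric group. By Lemma \ref{contract}, the result comes from a weight-preserving map $\beta$ of degree $n-1$. Only finitely many $n$ contribute, since the generators have positive weights.

For $n=2$, the polynomial $\Gamma_{12}$ is a multiple of $p_1^{h_1+h_2-1}$. It is divisible by $K_1$ or by $K_2$, so \eqref{solve} has a solution.

For $n\geq4$, any three of the $p_i$ are linearly independent in $P$. Write $\Gamma_{1j}=R_j\prod_{k\neq1,j}K_k$. Applying \eqref{gam} to $\Gamma_{ij}=\Gamma_{1j}-\Gamma_{1i}$ gives
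$$K_iR_j\equiv K_jR_i\pmod{K_1},\qquad i,j\geq2.$$
Multiplication by $K_3$ is injective on $P/(K_1,K_2)$, so $R_2\equiv K_2S\pmod{K_1}$ for some $S\in P$. Multiplication by $K_2$ is injective on $P/(K_1)$, so $R_j\equiv K_jS\pmod{K_1}$ for every $j\geq2$. Then
$$B_1=-S\prod_{k\neq1}K_k,\qquad B_j=(R_j-K_jS)\prod_{k\neq1,j}K_k$$
solve \eqref{solve}.

Finally let $n=3$. Write $\Gamma_{23}=K_1R_1$, $\Gamma_{31}=K_2R_2$ and $\Gamma_{12}=K_3R_3$, and lift the $R_i$ to $\CC[p_1,p_2,p_3]$. By \eqref{gam},
$$K_1R_1+K_2R_2+K_3R_3=(p_1+p_2+p_3)\,\tau$$
for a polynomial $\tau$. Its class modulo $(K_1,K_2,K_3)$ does not depend on the lifts, and it vanishes for coboundaries. If the class is zero, the lifts can be chosen so that $\sum K_iR_i=0$. Exactness of the Koszul complex then gives $R_3=K_1S_2-K_2S_1$ and its cyclic permutations, and $B_j=S_j\prod_{k\neq j}K_k$ solves \eqref{solve}.

It remains to locate the class of $\tau$. Identify $\CC[p_i]/(K_i)$ with $V_{h_i-1}^*$ so that $p_i$ acts as $f$; this space is zero if $h_i=\frac12$. The class of $\tau$ has degree $\sum_i(h_i-1)$, so it has $x$-weight zero in the tensor product. It is killed by $p_1+p_2+p_3$, hence it is $\slt$-invariant. A transposition of the three labels changes the sign of $\tau$, up to the Koszul sign. Letting the $a_i$ vary, we obtain an even, super-alternating, invariant trilinear form on $\fw$.
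\end{proof}

\begin{cor}\label{bound}
$\dim\Def(\CC[\ep])\leq\dim E$.
\end{cor}

\begin{proof}
The class of $\gamma$ depends linearly on the deformation. If it vanishes, the lifts can be chosen to satisfy \eqref{free}. They then define a homomorphism $\cO\otimes\CC[\ep]\to\cV$, which is an isomorphism because it is one modulo $\ep$.
\end{proof}

\section{The algebras $\cW(m)$}

Let $A$ be a commutative $\CC$-algebra and let $m\in X(A)$. Since $f$ is a skew derivation, $\kappa(fu,v)$ is a $2$-cocycle of the bracket. We may therefore form the vertex algebra over $A$ freely generated by fields $J_u$, for $u\in\fw$, and $\Phi_u$, for $u\in\fw_{1/2}$, with
\begin{gather*}
[J_u{}_\lambda J_v]=J_{[u,v]_m}+\lambda\kappa(u,v)-\kappa(fu,v),\\
[\Phi_u{}_\lambda\Phi_v]=\kappa(fu,v),\qquad[J_u{}_\lambda\Phi_v]=0.
\end{gather*}
For $u\in\fw_j$, the fields $J_u$ and $\Phi_u$ have weight $1-j$.

Put $\fn=\fw_{>0}$ and $\hat J_u=J_u+\Phi_u$ for $u\in\fn$, where $\Phi_u=0$ for $u\in\fw_{\geq1}$. These fields generate a current algebra of level zero for the nilpotent Lie superalgebra $\fn$. Adjoin the usual ghosts: $\varphi_u$ for $u\in\fn$, and $\varphi^\alpha$ dual to a homogeneous basis $u_\alpha$ of $\fn$. They have reversed parity and cohomological degrees $-1$ and $1$. For $u,u_\alpha\in\fw_j$, their weights are $1-j$ and $j$. Finally, tensor with $\cO(Q_{1/2})$. We obtain a graded vertex algebra $C(m)$ with the BRST differential $d$ of the currents $\hat J_u$. Define
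$$\cW(m)=H^0(C(m)).$$
The construction is natural, so $g\in G(A)$ induces an isomorphism $\cW(m)\to\cW(gm)$.

Suppose that $\slt$ acts through an $\slt$-triple in $\fg=(\fw\otimes A,[\,,]_m)$. Then the fields $J_u-\kappa(f,u)$ are affine currents of level $\kappa$, and $d$ is the differential of \cite{KRW}. Thus
\begin{equation}\label{krw}
\cW(m)=\cW^\kappa(\fg,f)\otimes\cO(Q_{1/2}).
\end{equation}

\begin{lemma}\label{special}
$C(0)$ has cohomology only in degree zero, and $\cW(0)\cong\cO$. As a complex of $\CC[T]$-modules, $C(0)$ is homotopy equivalent to $\cO$.
\end{lemma}

\begin{proof}
We may ignore the factor $\cO(Q_{1/2})$. For $m=0$, all brackets of generators are central and $d$ is linear. So $C(0)=\Sym(\cL)$, where $\cL^{-1}\to\cL^0\to\cL^1$ is the complex of free $\CC[T]$-modules spanned by the generators.

The first map sends $\varphi_u$ to $\pm\hat J_u$, and is injective. Its cokernel consists of the fields $J[u]:=J_{u(-T)}$ with $u(\lambda)\in\fw_{\leq1/2}[\lambda]$. Since
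$$[J[u]_\lambda J_v]=\kappa\big((\lambda-f)u(\lambda),v\big),$$
the second map is, up to signs, the projection of $(\lambda-f)u$ to $\fw_{<0}[\lambda]\cong\fn^*[\lambda]$. It is onto, because $f:\fw_{j+1}\to\fw_j$ is onto for $j<0$.

To find its kernel, consider a summand $V_j$ of $\fw$. Choose a nonzero $v\in V_j$ of $x$-weight $i\in\{0,\frac12\}$, and put $N=j+i$. An element of the kernel is determined by its lowest weight component, and the kernel is freely generated over $\CC[\lambda]$ by
$$u_v=\sum_{k=0}^N\lambda^{N-k}f^kv,\qquad(\lambda-f)u_v=\lambda^{N+1}v.$$
The field $W_v=J[u_v]$ has weight $j+1$. If $v'$ comes from another copy of $V_j$, then
$$[W_v{}_\lambda W_{v'}]=\lambda^{N+1}\kappa\big(v,u_{v'}(-\lambda)\big)=\pm\lambda^{2j+1}\kappa(v,f^{2i}v').$$
Fields coming from different $j$ have bracket zero. After rescaling, this is \eqref{free}.

The cohomology of $\cL$ is thus free over $\CC[T]$ and lies in degree zero. Hence $\cL$ is homotopy equivalent to its cohomology, and we take symmetric algebras.
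\end{proof}

We use the fields $W_v$ to identify $\cW(0)$ with $\cO$, equivariantly for $G$. For an Artinian local base and $m\equiv0\pmod\fm$, the lemma already shows that $\cW(m)$ is a deformation of $\cO$. For other bases we use the structure theorem of Kac and Wakimoto, in the following form.

\begin{prop}\label{structure}
For every $A$ and $m\in X(A)$, the complex $C(m)$ has cohomology only in degree zero. The algebra $\cW(m)$ is freely generated over $A$ by fields indexed by a basis of $Q$, and its formation commutes with base change.
\end{prop}

\begin{proof}
This is \cite[Theorem 4.1]{KW}, which is stated for simple $\fg$ over $\CC$. We recall the argument to show that these hypotheses are not used.

For $u\in\fw_{\leq0}$, add to $J_u$ the ghost bilinear that describes the action of $u$ on $\fw/\fw_{\leq0}\cong\fn$, and call the result $\tilde J_u$. The formulas for $d\tilde J_u$ and for the brackets of these fields \cite[\S2]{KW} follow from the Jacobi identity and the invariance of $\kappa$. When written in terms of our $J_u$, they involve $f$ only through the cocycle $\kappa(fu,v)$.

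They give a decomposition of complexes $C(m)=C_+\otimes C_-$. Here $C_+$ is freely generated by the $\varphi_u$ and $d\varphi_u$, so its cohomology is $A$. The factor $C_-$ is freely generated by the $\tilde J_u$, $\Phi_u$, $\varphi^\alpha$ and $Q_{1/2}$. All of these have positive weight, so the weight spaces of $C_-$ have finite rank.

On a generator $\tilde J_u$ or $\Phi_u$, the differential is
$$\sum_\alpha\pm\kappa(fu,u_\alpha)\varphi^\alpha$$
plus terms that are quadratic or contain a derivative, and $d\varphi^\alpha$ is quadratic. Filter $C_-$ by the number of derivatives in a PBW monomial, and then by the number of factors. Reordering corrections increase the number of derivatives. The associated graded complex is therefore the Koszul complex of the surjection $f:\fw_{\leq1/2}\to\fw_{<0}$, and does not involve $m$.

Its cohomology is $\Sym(\CC[T]\otimes(\fw^f\oplus Q_{1/2}))\otimes A$, in degree zero. The filtration is finite on each weight space, and the assertions follow.
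\end{proof}

\section{The bracket on wedge modes}

For a vertex algebra $\cV$, put $\fL(\cV)=\cV[z]/(T+\partial_z)\cV[z]$. This is a Lie superalgebra, with
$$[v\otimes\phi,w\otimes\psi]=\sum_{k\geq0}\frac1{k!}\,v_{(k)}w\otimes\phi^{(k)}\psi.$$
The elements $1\otimes\phi$ vanish in it.

Let $A$ be an Artinian local base. Let $\cV$ be a deformation of $\cO$, or a complex $C(m)$ with $m\equiv0\pmod\fm$. Modulo $\fm$, the operator $T$ is injective on $\cV/A1$, and so $T+\partial_z$ is injective on $(\cV/A1)[z]$. Consequently $\fL(\cV)$ is free over $A$, with reduction $\fL(\cV/\fm\cV)$.

By Lemma \ref{special}, $\fL(C(0))$ has cohomology $\fL(\cO)$, in degree zero. It follows that the natural homomorphism
\begin{equation}\label{liso}
\fL(\cW(m))\longrightarrow H^0\big(\fL(C(m))\big)
\end{equation}
is an isomorphism, since both sides are free with the same reduction.

For $\xi\in\fw$, define
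$$J(\xi)=\sum_{k\geq0}J_{f^k\xi}\otimes\frac{z^k}{k!}\in\fL(C(m)).$$
Since $e^{zf}$ is an automorphism of the bracket, we have
\begin{equation}\label{exact}
[J(\xi),J(\eta)]=J([\xi,\eta]_m).
\end{equation}

\begin{lemma}\label{wedge}
For $m=0$, the element $J(\xi)$ is central and closed. Taking its class defines an injection $\iota$ from $\fw$ into the center of $\fL(\cO)$. The image is spanned by the wedge modes $a\otimes z^k$, with $a\in Q_h$ and $0\leq k\leq2h-2$.
\end{lemma}

\begin{proof}
Put $u(z)=e^{zf}\xi$. The adjoint action of $J(\xi)$ is induced by a $\CC[z]$-linear derivation of $\Sym(\cL)[z]$. It kills the generators other than the $T^kJ_v$, and sends $T^kJ_v$ to $\partial_z^k\kappa(u'-fu,v)=0$. So $J(\xi)$ is central. It is closed because $d$ is the adjoint action of a mode.

Its class is linear in the fields $W_v$. Coboundaries of linear modes involve only $\fn$, and the lowest weight component of $W_v\otimes\psi$ is $\psi f^Nv$. Thus, for $\xi$ in a summand $V_j$, we have $\iota(\xi)=W_v\otimes\psi$, where $\psi f^Nv$ is the lowest weight component of $e^{zf}\xi$. The map $\xi\mapsto\psi$ is a bijection from $V_j$ to the polynomials of degree at most $2j$.
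\end{proof}

\begin{lemma}\label{hayashi}
Suppose that $\fm^2=0$ and $m\in E\otimes\fm$. If $\tilde\xi,\tilde\eta\in\fL(\cW(m))$ are any lifts of $\iota(\xi),\iota(\eta)$, then
$$[\tilde\xi,\tilde\eta]=\iota([\xi,\eta]_m)\in\fL(\cO)\otimes\fm.$$
\end{lemma}

\begin{proof}
The Jacobi identity for $m$ holds because $\fm^2=0$. Under \eqref{liso}, we may represent $\tilde\xi$ by a cocycle $J(\xi)+y_\xi$ with $y_\xi\in\fm\fL(C(m))$, and likewise for $\tilde\eta$. Since $J(\xi)$ and $J(\eta)$ are central modulo $\fm$, the terms $y_\xi$ and $y_\eta$ do not contribute to the bracket. Now apply \eqref{exact}.
\end{proof}

\begin{cor}\label{tangent}
The map $m\mapsto\cW(\ep m)$ is a linear isomorphism $E\to\Def(\CC[\ep])$.
\end{cor}

\begin{proof}
It is linear by compatibility with base change. It is injective by Lemma \ref{hayashi}, and hence bijective by Corollary \ref{bound}.
\end{proof}

\begin{lemma}\label{second}
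Let $\cV$ be a deformation over a local base with $\fm^3=0$. Suppose that its reduction modulo $\fm^2$ is $\cW(m)$, where $m\in E\otimes\fm$. Then $m$ satisfies the Jacobi identity.
\end{lemma}

\begin{proof}
Choose an even $A$-linear lift $\xi\mapsto\tilde\xi\in\fL(\cV)$ of $\iota$. By Lemma \ref{hayashi}, $[\tilde\xi,\tilde\eta]$ is congruent to the lift of $[\xi,\eta]_m$ modulo $\fm^2\fL(\cV)$. Since $\iota(\zeta)$ is central, $[\tilde\zeta,\fm^2\fL(\cV)]=0$. Therefore
$$[\tilde\zeta,[\tilde\xi,\tilde\eta]]=\iota\big([\zeta,[\xi,\eta]_m]_m\big)\in\fL(\cO)\otimes\fm^2.$$
The claim follows from the Jacobi identity in $\fL(\cV)$ and the injectivity of $\iota$.
\end{proof}

\section{The classification}

\begin{thm}\label{main}
Let $(A,\fm)$ be a local base.
\begin{enumerate}
\item Every deformation of $\cO$ over $A$ is isomorphic to $\cW(m)$ for some $m\in X(A)$ with $m\equiv0\pmod\fm$.
\item For two such points $m$ and $m'$, every isomorphism $\cW(m)\to\cW(m')$ of graded vertex algebras over $A$ is induced by a unique $g\in G(A)$ with $gm=m'$.
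\end{enumerate}
The completed local ring of $X$ at the origin is a hull for $\Def$.
\end{thm}

\begin{proof}
Let $(S,\fm_S)$ be the completed local ring of $E$ at the origin, and let $\fj\subset S$ be the ideal of $X$. By Corollary \ref{tangent}, there is a hull $S/\ffi$ whose first-order family is $\cW(m)$ for the tautological element $m$.

The family $\cW(m)$ over $S/\fj$ is induced by a homomorphism $S/\ffi\to S/\fj$ that is the identity to first order. Lift it to an automorphism of $S$, and use this to change the presentation of the hull. We may then assume that $\ffi\subset\fj$, and that the versal family restricts to $\cW(m)$ over $S/\fj$.

Apply Lemma \ref{second} over $S/(\ffi+\fm_S^3)$. It shows that each Jacobi quadric lies in $\ffi+\fm_S^3$. Since $\ffi\subset\fj$, we get $\fj=\ffi+(\fj\cap\fm_S^3)$. The ideal $\fj$ is generated by quadratic forms, so $\fj\cap\fm_S^3=\fm_S\fj$. By Nakayama's lemma, $\fj=\ffi$. This proves (1) and the last assertion.

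For (2), we may assume that $A$ is Artinian, since uniqueness lets us pass to the limit. We induct on the length of $A$. The case $A=\CC$ is Lemma \ref{aut}. Let $I\neq0$ be an ideal with $\fm I=0$. By induction and the smoothness of $G$, we may assume that the isomorphism is the identity modulo $I$, and that $m'=m+\delta$ with $\delta\in E\otimes I$.

The structure constants of two deformations that agree modulo $I$ differ by a first-order deformation with coefficients in $I$. Base change along $A\times_{A/I}A\cong A\times_\CC(\CC\oplus I)$ shows that, for $\cW(m)$ and $\cW(m+\delta)$, its class is $\delta$. An isomorphism congruent to the identity modulo $I$ makes this class trivial. So $\delta=0$ by Corollary \ref{tangent}.

The isomorphism is now of the form $1+D$, where $D$ is a derivation of $\cO$ with coefficients in $I$. By Lemma \ref{aut}, it is induced by a unique element of $G(A)$ congruent to $1$ modulo $I$. That element fixes $m$, because $\fm I=0$.
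\end{proof}

\begin{example}
For $Q=Q_1$, the action of $\slt$ is trivial and there are no ghosts. So the deformations of $\cH(n)\otimes\cA(r)$ mentioned in \cite{CLI}, namely the affine vertex superalgebras, are the only ones. The algebra $\cA(r)$ is rigid, since an even trilinear form on a purely odd space is zero.
\end{example}

We now pass from formal deformations to actual vertex algebras. A vertex algebra freely generated by $Q$ is determined by the $\lambda$-brackets of its generators, written in an ordered PBW basis. By \cite{DKI}, a choice of brackets occurs exactly when it satisfies the axioms of a nonlinear Lie conformal superalgebra, and the resulting vertex algebra is universal for these brackets. The axioms are polynomial in finitely many structure constants. They define an affine variety $\cX$, of which $\cO$ is a point.

\begin{thm}\label{open}
There is a Zariski open neighborhood of $\cO$ in $\cX$, each of whose points is isomorphic to $\cW(m)$ for some $m\in X(\CC)$. In particular, all but finitely many members of an irreducible algebraic curve in $\cX$ through $\cO$ are of this form.
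\end{thm}

\begin{proof}
Apply Proposition \ref{structure} over the coordinate ring of $X$. It shows that $\cW(m)$ has generators whose structure constants are regular functions of $m$.

An isomorphism from a point $\cV\in\cX$ to $\cW(m)$ is a choice of images of the generators that have the brackets of $\cV$ and strongly generate $\cW(m)$. The first condition is closed, and the second is the nonvanishing of a determinant. So the triples consisting of $\cV$, $m$ and an isomorphism form a scheme of finite type. Its image $Y\subset\cX$ is constructible.

If $Y$ contains no neighborhood of $\cO$, there is a smooth curve mapping to $\cX$, with one point sent to $\cO$ and with generic point outside $Y$. Completing at that point gives structure constants in $\CC[[\hbar]]$, and hence a freely generated vertex algebra over $\CC((\hbar))$. The $\CC[[\hbar]]$-span of its PBW monomials is a subalgebra, since the reordering rules involve only the structure constants and rational numbers. This subalgebra is a deformation of $\cO$. By Theorem \ref{main} it is some $\cW(m)$, so the generic point lies in $Y$. This is a contradiction.
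\end{proof}

\section{Deformable $\cW$-algebras and Poisson vertex algebras}

Let $\cV$ be a deformation of $\cO$ over $\CC[[\hbar]]$. We call it a {\it deformable $\cW$-algebra} if there is an element $L$ of weight two, reducing to a nonzero element of $Q_2$, such that $\hbar^{-1}L$ is a conformal vector of $\cV[\hbar^{-1}]$ inducing the given grading and translation. This is the limit considered in \cite{BW}: the central charge is of order $\hbar^{-2}$, and the generators are normalized to have finite, nondegenerate two-point functions.

\begin{thm}\label{bw}
Let $\cV$ be a deformable $\cW$-algebra. There is a Lie superalgebra $\fg$ on $\fw[[\hbar]]$, with invariant form $\kappa$ and an $\slt$-triple $e,x,f\in\fg$, such that over $\CC((\hbar))$,
$$\cV[\hbar^{-1}]\cong\cW^{\hbar^{-2}\kappa}(\fg,f)\otimes\cO(Q_{1/2}).$$
If $\fg^0=\fg/\hbar\fg$ is a semisimple Lie algebra, the first factor is $\cW^{k(\hbar)}(\fg^0,f)$, with a level in $\hbar^{-2}\CC[[\hbar]]^\times$ on each simple factor.
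\end{thm}

\begin{proof}
By Theorem \ref{main}, $\cV\cong\cW(m)$ with $m$ divisible by $\hbar$. Let $\fg$ be $\fw[[\hbar]]$ with the bracket defined by $m/\hbar$. We show that the action of $\slt$ on $\fg$ is inner.

In $\fL(\cV)$ we have
$$[L\otimes z,v\otimes\psi]=\hbar\,v\otimes\big((\wt v-1)\psi-z\psi'\big).$$
For $\xi\in\fw_j$, the field $J_{f^k\xi}$ has weight $1-j+k$. Hence $\hbar^{-1}\ad(L\otimes z)$ acts on $\iota(\xi)$ by $-j$ modulo $\hbar$. By Lemma \ref{wedge}, $L\otimes z$ reduces to $\iota(t)$ for some $t\in\fw$. Lemma \ref{hayashi} now shows that the derivation $x+\ad t$ of $\fg$ is divisible by $\hbar$.

Let $D$ be the Lie algebra of even derivations of $\fg$ modulo inner ones. It is a finitely generated $\CC[[\hbar]]$-module, and the image of $x$ lies in the ideal $\hbar D$. Since $\slt$ is simple, its whole image lies in $\hbar D$. Since $\slt$ is perfect, the image lies in $\hbar^nD$ for every $n$, and so it is zero.

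Thus $\slt$ acts by inner derivations. Central extensions of $\slt$ split, so the action comes from a triple in $\fg$. Over $\CC((\hbar))$, multiplication by $\hbar$ identifies $(\fw,m,\kappa)$ with $(\fg,\hbar^{-2}\kappa)$. The first assertion follows from \eqref{krw} and Proposition \ref{structure}.

If $\fg^0$ is semisimple, Whitehead's lemmas give an isomorphism $\fg\cong\fg^0[[\hbar]]$ under which the triple is constant. On each simple factor, $\kappa$ is a unit multiple of the Killing form.
\end{proof}

\begin{cor}
Over $\CC((\hbar))$, a deformable $\cW$-algebra with even generators of weights $2,3,\dots,N$ is a principal $\cW$-algebra of $\mathfrak{sl}_N$. One with even generators of weights $2,4,\dots,2n$ is a principal $\cW$-algebra of $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n+1}$.
\end{cor}

\begin{proof}
In both cases $\fg^0$ is a multiplicity-free $\slt$-module with no trivial summand. Each ideal is an $\slt$-submodule, so $\kappa$ is nondegenerate on it and it is a direct factor. The center is zero, so $\fg^0$ is semisimple. Each simple factor contains a copy of $V_1$, so $\fg^0$ is simple. The element $f$ is distinguished, because $V_0$ does not occur.

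In type $A$, a distinguished nilpotent is principal. In the other classical types, each Jordan block of size greater than one contributes a copy of $V_1$, so $f$ is again principal. The exponents then give the stated types.

An exceptional algebra never has dimension $N^2-1$, and has dimension $n(2n+1)$ only for $E_6$ with $n=6$. In that case $f$ would be principal, since $\fg^0$ would have six summands. But $E_6$ has even exponents.
\end{proof}

\subsection{The Poisson case}
Proposition \ref{first} involves only brackets in which one argument is a generator. These are the same in $\cO$ and in the Poisson vertex algebra $\Sym(\CC[T]\otimes Q)$ with bracket \eqref{free}. Sections 4 and 5 also apply to Poisson vertex algebras, with the classical BRST complex in place of $C(m)$; the only change is that reordering corrections are absent. Write $\cW^{\rm cl}(m)$ for the resulting classical $\cW$-algebra.

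\begin{thm}\label{poisson}
Let $\cP$ be a graded Poisson vertex algebra structure on the differential algebra $\Sym(\CC[T]\otimes Q)$. Suppose that the brackets of the generators have constant terms \eqref{free}. Then $\cP\cong\cW^{\rm cl}(m)$ for some $m\in X(\CC)$, which is unique up to the action of $G$.
\end{thm}

\begin{proof}
Write the bracket of generators as $\sum_r\gamma^{(r)}$, where $\gamma^{(r)}$ has degree $r$. Rescaling the generators and the bracket shows that $\sum_r\hbar^r\gamma^{(r)}$ defines a deformation $\cP_\hbar$ of the free structure. By Corollary \ref{tangent}, its first-order class is an element $m\in E$. By Lemma \ref{second}, $m\in X(\CC)$.

Give each generator of the classical BRST complex of $\hbar m$ degree $1$, and give $\hbar$ degree $-1$. The differential is then homogeneous of degree zero, and the bracket is homogeneous of degree $-2$. Choosing homogeneous generators of $\cW^{\rm cl}(\hbar m)$, we find that its bracket has the form $\sum_r\hbar^r\delta^{(r)}$, with $\delta^{(0)}=\gamma^{(0)}$. Setting $\hbar=1$ gives $\cW^{\rm cl}(m)$.

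Suppose that $r\geq1$ and that $\gamma^{(s)}=\delta^{(s)}$ for all $s<r$. Comparing the two Jacobi identities in degree $r-1$ shows that $\gamma^{(r)}-\delta^{(r)}$ is a cocycle. It is a coboundary: for $r=1$ by the choice of $m$, and for $r\geq2$ by Proposition \ref{first}. A change of generators $a\mapsto a+\beta(a)$, with $\beta$ of degree $r+1$, therefore makes the brackets agree through degree $r$. The degrees that occur are bounded in terms of the weights, so the process ends with an isomorphism.

For uniqueness, an isomorphism between two such algebras rescales to an isomorphism of their families $\cP_\hbar$. Its reduction modulo $\hbar$ lies in $G$, by the proof of Lemma \ref{aut}, and carries one first-order class to the other.
\end{proof}

\end{document}
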